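\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\wn}[1]{\lVert #1\rVert_{\mathrm{A}}}

\title{Improved bounds for Erd\H{o}s--Szekeres products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f(n)$ be the infimum of $\max_{|z|=1}|(1-z^{a_1})\cdots(1-z^{a_n})|$ over all positive integers $a_1,\ldots,a_n$. An old conjecture asserts that $f(n)$ grows faster than every power of $n$, while the best lower bound in the literature is Tang's $f(n)\geq 2\sqrt n$. We prove that $f(n)\geq\exp\bigl((\log n)^{2-o(1)}\bigr)$. This follows from a sharp theorem of Littlewood type: the least possible $L^1$ norm of the logarithm of the modulus of such a product is $(\log n)^{2+o(1)}$. The proof adapts Beker's device of discarding non-reduced fractions to arcs whose centres are not known in advance.
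\end{abstract}

\maketitle

\section{Introduction}

How small can a product of $n$ binomials $1-z^a$ be on the whole unit circle? In 1959, Erd\H{o}s and Szekeres \cite{ES} asked for the order of growth of
\[
f(n):=\inf_{a_1,\ldots,a_n\geq1}\ \max_{|z|=1}\ \prod_{i=1}^n|1-z^{a_i}|,
\]
where the integers $a_i$ need not be distinct. A first lower bound is easy. The polynomial $\prod_i(1-z^{a_i})$ vanishes to order $n$ at $1$, so by Descartes' rule it has more than $n$ non-zero coefficients. These are integers, and Parseval's identity gives $f(n)>\sqrt n$.

Erd\H{o}s and Szekeres obtained $f(n)\geq\sqrt{2n}$, and the constant was recently improved by Tang \cite{Tang}. Stronger bounds are known under restrictions on the exponents; see Bourgain and Chang \cite{BC} and the references in \cite{Tang}. The upper bound has been lowered many times, most recently by Belov and Konyagin \cite{BK}. Together, these results give the following.

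\begin{theorem}[\cite{Tang,BK}]\label{thm:old}
$2\sqrt n\leq f(n)\leq\exp\bigl(O((\log n)^4)\bigr)$.
\end{theorem}

It has long been conjectured that $f(n)$ grows faster than every power of $n$; see \cite[\S1]{Tang} and the list of open problems in Borwein's book \cite{Borwein}. We prove the conjecture with a bound of the same shape as that of Belov and Konyagin, though with a smaller exponent.

\begin{theorem}\label{thm:new}
$f(n)\geq\exp\bigl((\log n)^{2-o(1)}\bigr)$.
\end{theorem}

Write $e(\theta)=e^{2\pi i\theta}$. The function $\log|1-e(\theta)|$ has mean zero, and the supremum of a real function of mean zero is at least half its $L^1$ norm. Theorem \ref{thm:new} therefore follows from the next result, which determines the exponent in the $L^1$ version of the problem.

\begin{theorem}\label{thm:L1}
As $n\to\infty$,
\[
\inf_{a_1,\ldots,a_n\geq1}\int_0^1\Bigl|\sum_{i=1}^n\log|1-e(a_i\theta)|\Bigr|\,d\theta=(\log n)^{2+o(1)}.
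\]
The same holds with $\{a_i\theta\}-\frac12$ in place of $\log|1-e(a_i\theta)|$.
\end{theorem}

For comparison, the least $L^1$ norm of a sum of $n$ exponentials $e(a_i\theta)$ has order $\log n$. This is Littlewood's conjecture, proved by Konyagin \cite{Konyagin} and by McGehee, Pigno and Smith \cite{MPS}. Our second logarithm comes from a sum over denominators, and we reach it through an idea from Beker's work on non-vanishing transversals \cite{Beker}.

Section \ref{sec:outline} explains the strategy and reduces everything to one proposition. The ingredients of its proof occupy Sections \ref{sec:test}--\ref{sec:sums} and are combined in Section \ref{sec:together}. Section \ref{sec:remarks} discusses what remains open.

\subsection{Notation}
We write $\T=\R/\Z$, and $\|y\|$ for the distance from $y$ to $\Z$. For functions on $\T$ we put $\langle\phi,\psi\rangle=\int\phi\overline\psi$ and $T_m\phi(\theta)=\phi(m\theta)$. The \emph{spectrum} of a function is the set of frequencies in its Fourier series. For finitely supported $u\colon\Z\to\R$, let
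\[
\widehat u(\theta)=\sum_au(a)e(a\theta),\qquad\wn u=\|\widehat u\|_1.
\]
Then $\|u\|_\infty\leq\wn u$ and $\wn{uv}\leq\wn u\wn v$, and a finite interval $I$ has $\wn{1_I}\ll\log(|I|+1)$. The letter $p$ always denotes a prime, and $n$ is assumed to be large.

\section{Outline of the argument}\label{sec:outline}

\subsection{The sieve approach}

Let $c\colon\Z\to\Z$ be finitely supported, with $c(0)=0$ and $\sum_a|c(a)|=n$. Put $\ell=\log n$ and
\[
F=\widehat c,\qquad G=G_c=\sum_{m\geq1}\frac{T_mF}{m}.
\]
The series converges in $L^2$. Indeed, treating each $a$ separately, we have
\begin{equation}\label{eq:tail}
\Bigl\|\sum_{m>V}\varepsilon_m\frac{T_mF}{m}\Bigr\|_2\leq nV^{-1/2}
\end{equation}
for every integer $V\geq1$ and all $|\varepsilon_m|\leq1$. We shall prove the following.

\begin{theorem}\label{thm:general}
Uniformly in $c$, we have $\|G_c\|_1\geq(\log n)^{2-o(1)}$.
\end{theorem}

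To deduce Theorem \ref{thm:L1}, take $F(\theta)=\sum_i\bigl(e(a_i\theta)\pm e(-a_i\theta)\bigr)$, with $2n$ in place of $n$. The plus sign gives $G=-2\sum_i\log|1-e(a_i\theta)|$, and the minus sign gives $|G|=2\pi|\sum_i(\{a_i\theta\}-\frac12)|$. This yields the lower bounds. For the upper bounds take $a_i=i$. Then $\|F\|_1\ll\log n$, and \eqref{eq:tail} with $V=n^2$ gives $\|G\|_1\ll(\log n)^2$.

Series like $G$ arise in the study of sum-free subsets \cite{Bourgain,Bedert,HZ}. In that setting Bourgain \cite{Bourgain} observed that unwanted dilates can be sifted out. We need a slight variant of his observation.

\begin{lemma}\label{lm:sieve}
Let $\cP$ be a set of primes not exceeding $n^4$, and put
\[
Z=\prod_{p\in\cP}\Bigl(1+\frac1p\Bigr),\qquad H=\prod_{p\in\cP}\Bigl(1+\frac{T_p}p\Bigr)F.
\]
Then $\|H\|_1\ll\ell Z^{-1}\|G\|_1+1$.
\end{lemma}

\begin{proof}
The operator $\prod_{p\leq n^4}(1-T_p/p)$ removes from $G$ exactly the terms whose index has a prime factor at most $n^4$. By \eqref{eq:tail}, the result is within $1/n$ of $F$ in $L^1$. Hence $H$ is within $Z/n\ll1$ of
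\[
\prod_{p\in\cP}\Bigl(1-\frac{T_{p^2}}{p^2}\Bigr)\prod_{p\leq n^4,\ p\notin\cP}\Bigl(1-\frac{T_p}p\Bigr)G.
\]
Each $T_m$ is an isometry of $L^1$, so Mertens' theorem completes the proof.
\end{proof}

Taking $\cP=\emptyset$ and applying Littlewood's conjecture to $F$ gives only $\|G\|_1\gg1$. This loses two logarithms: one is paid for the sieve, and the other is carried by the dilates that were removed.

\subsection{The new approach}

We keep most of the dilates. Suppose first that $F$ is the Dirichlet kernel, so that $F$ has mass about $\log n$ on a short arc around $0$. Then $T_mF/m$ has mass about $(\log n)/m$ on short arcs around the fractions $i/m$. We would like to add up these masses, but the arcs for different $m$ overlap heavily.

Beker \cite{Beker} met the same obstacle when estimating $\int_0^1\min_{a\in A}\{a\theta\}\,d\theta$. His remedy was to index the intervals by reduced fractions, as in the Duffin--Schaeffer problem. Little mass is lost in this way, and M\"obius cancellation makes different denominators almost orthogonal. We likewise restrict a test function for $T_mF$ to reduced fractions. For general $c$, this raises two difficulties.

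First, the mass of $F$ need not lie near rationals, so the word `reduced' has no evident meaning. In Section \ref{sec:test} we use additive structure to find mass $(\log n)^{1-o(1)}$ on sets of the form $\|x\theta-\alpha\|\leq2w$, with few pairs $(x,\alpha)$ and very small $w$. In Section \ref{sec:reduced} we define reduced fractions relative to $\alpha$.

Second, $F$ itself might have mass near reduced fractions with denominator $d>1$, and this could cancel the mass of $T_dF/d$. To rule this out, we construct in Section \ref{sec:identity} a function $\nu$ of small support which is close to $1$ on the relevant part of the support of $c$. The corresponding part of $F$ is then almost unchanged by repeated convolution with $\widehat\nu$. In Section \ref{sec:sums} we show that such a convolution has very little mass near reduced fractions, because a sum of many fractions usually has too many primes in its denominator.

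It is convenient to know that the frequencies are not too large. The next statement is a version of Bedert's modelling argument \cite{Bedert}, and is proved in Appendix \ref{app:model}.

\begin{proposition}\label{prop:model}
If $\|G_c\|_1\leq\ell^2$, then there is a function $c'\colon\Z\to\Z$ supported in $[-\exp(\ell^9),\exp(\ell^9)]\setminus\{0\}$ with $\sum_a|c'(a)|=n$ and $\|G_{c'}\|_1=\|G_c\|_1+O(1)$.
\end{proposition}

Let $A$ be the support of $c$. In proving Theorem \ref{thm:general} we may thus assume, after reflecting $c$ if necessary, that
\begin{equation}\label{eq:standing}
\|G\|_1\leq2\ell^2,\qquad\max_{a\in A}|a|\leq\exp(\ell^9),\qquad|A\cap[1,\infty)|\geq|A|/2.
\end{equation}
These assumptions are in force in Sections \ref{sec:test}--\ref{sec:together}. Lemma \ref{lm:sieve} with $\cP=\emptyset$ gives $\wn c\ll\ell^3$. Consequently
\begin{equation}\label{eq:K}
\wn{c1_I}\leq K:=\ell^{13}
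\end{equation}
for every finite or infinite interval $I$. In particular $|c|\leq K$ and $|A|\geq n/K$.

Fix $\delta\in(0,1/100)$, on which implied constants may depend, and set
\begin{gather*}
X=\lceil\exp(\ell^\delta)\rceil,\qquad Q=\exp(\ell^{7\delta}),\qquad Q'=\lceil\exp(\ell^{1-\delta})\rceil,\\
k=\lceil2\log\ell\rceil,\qquad r=2k+1,\qquad M=(Q')^k,\qquad w=M^{-20}.
\end{gather*}
We shall often use that $\ell^{O(k)}=X^{o(1)}$. Our task is to prove the following.

\begin{proposition}\label{prop:main}
There is a set $\cP$ of primes in $(Q,Q']$ for which, in the notation of Lemma \ref{lm:sieve},
\[
Z\asymp\ell^{1-8\delta}\qquad\text{and}\qquad\|H\|_1\gg\frac{\ell^{1-\delta}Z}{\log\ell}.
\]
\end{proposition}

\section{The basic test functions}\label{sec:test}

We recall the tools we need. Let $B,B',B''$ be finite non-empty sets of integers, let $L\geq2$, and let $E(B)$ be the number of solutions of $b_1+b_2=b_3+b_4$ in $B$. For the first three statements see \cite{TV}.
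\begin{itemize}
\item \emph{Balog--Szemer\'edi--Gowers.} If $E(B)\geq|B|^3/L$, then some $B_0\subseteq B$ has $|B_0|\geq L^{-O(1)}|B|$ and $|B_0+B_0|\leq L^{O(1)}|B_0|$.
\item \emph{Pl\"unnecke--Ruzsa.} If $|B+B|\leq L|B|$ or $|B-B|\leq L|B|$, then $|sB-s'B|\leq L^{s+s'}|B|$.
\item \emph{Ruzsa's triangle inequality.} $|B|\,|B'-B''|\leq|B'-B|\,|B-B''|$.
\item \emph{Sanders} \cite[Theorem 1.1]{Sanders}. If $|B+B|\leq L|B|$, then $2B-2B$ contains a proper symmetric generalized arithmetic progression of dimension $O(\log^62L)$ and size at least $\exp(-O(\log^72L))|B|$.
\item \emph{The large sieve} \cite{Montgomery}. If the points $y_i\in\T$ are at least $1/V$ apart, then $\sum_i|\sum_{v=1}^Vb_ve(vy_i)|^2\leq2V\sum_v|b_v|^2$.
\end{itemize}
Put $B^+=B+B-B$ and $\nu_B=|B|^{-1}1_{B-B}*1_B$. This classical cutoff satisfies
\begin{equation}\label{eq:nuB}
1_B\leq\nu_B\leq1_{B^+},\qquad\wn{\nu_B}\leq(|B-B|/|B|)^{1/2},
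\end{equation}
the last by Cauchy--Schwarz and Parseval. For $B\subseteq A$, put
\[
S_B(\theta)=\frac1{|B|}\sum_{a\in B}\operatorname{sgn}(c(a))e(a\theta).
\]
The next lemma is well known; compare \cite[\S5]{Bedert}.

\begin{lemma}\label{lm:energy}
Let $I$ be an interval with $|A\cap I|\leq W$, and let $B\subseteq A\cap I$ have at least $W/L$ elements. Then some $B_0\subseteq B$ has $|B_0|\geq(KL)^{-O(1)}W$ and $|B_0+B_0|\leq(KL)^{O(1)}|B_0|$.
\end{lemma}

\begin{proof}
Let $u=c1_I$, so that $\|\widehat u\|_1\leq K$ and $\|\widehat u\|_2\leq KW^{1/2}$. By H\"older's inequality,
\[
1\leq\langle\widehat u,S_B\rangle\leq\|\widehat u\|_1^{1/2}\|\widehat u\|_2^{1/2}\|S_B\|_4\leq KW^{1/4}E(B)^{1/4}/|B|.
\]
Thus $E(B)\geq|B|^3/(K^4L)$, and the Balog--Szemer\'edi--Gowers theorem applies.
\end{proof}

Call an integer $j$ a \emph{level} if $n^{1/2}\leq X^j\leq n^{2/3}$. The number of levels is $J\asymp\ell^{1-\delta}$. List $A$ in decreasing order and, for a level $j$, consider the elements in positions $X^{j-1}+1,\ldots,X^j$. By \eqref{eq:standing} they are positive, and at least $X^j/\ell^{10}$ of them lie in one dyadic interval. Let $I_j$ be the smallest interval containing the latter elements, and let $t_j=\min I_j$. Then $t_j$ decreases with $j$, and
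\begin{equation}\label{eq:levels}
I_j\subseteq[t_j,2t_j],\qquad|A\cap I_j|\geq X^j/\ell^{10},\qquad|A\cap[t_j,\infty)|\leq X^j.
\end{equation}

\begin{lemma}\label{lm:pieces}
For each level $j$ there are a trigonometric polynomial $D_j$ with spectrum in $I_j$, a positive integer $x_j\leq M^{-40}t_j$, and a set $Y_j\subseteq[0,1)$ of size at most $\ell^{O(1)}$, such that
\begin{enumerate}
\item[(i)] $|D_j|\leq1$, $\langle F,D_j\rangle\geq1$ and $\|D_j\|_1\leq\ell^{O(1)}X^{-j}$;
\item[(ii)] $|D_j(\theta)|\leq K^{-2}$ unless $\|x_j\theta-\alpha\|\leq w$ for some $\alpha\in Y_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lm:energy} gives $B\subseteq A\cap I_j$ with $|B|\geq\ell^{-O(1)}X^j$ and $|B+B|\leq\ell^{O(1)}|B|$. Put $u=c1_{I_j}\nu_B$, $U=\sum_a|u(a)|$ and $D_j=\widehat u/U$. Since $U\geq|B|$ and $c^2\geq|c|$, part (i) follows from \eqref{eq:K} and \eqref{eq:nuB}.

By Sanders' theorem, $2B-2B$ contains a proper symmetric progression of dimension $(\log\ell)^{O(1)}$ and size at least $n^{1/3}$. Its longest side has length at least $\exp(\ell/(\log\ell)^{O(1)})$. Hence, with $V=M^{41}$, there is $x_j\geq1$ such that $vx_j\in2B-2B$ whenever $|v|\leq V$. In particular $Vx_j\leq2t_j$, which gives the bound on $x_j$.

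Partition $\Z$ into progressions of length $V$ and difference $x_j$. Those that meet the support of $u$ lie in $4B-3B$, so there are at most $\ell^{O(1)}|B|/V$ of them. Suppose that the points $x_j\theta_i$ are at least $1/V$ apart. Applying Cauchy--Schwarz over the progressions and the large sieve within each, we get
\[
\sum_i|\widehat u(\theta_i)|^2\leq\frac{\ell^{O(1)}|B|}{V}\cdot2V\sum_a|u(a)|^2\leq\ell^{O(1)}U^2.
\]
So at most $\ell^{O(1)}$ such $\theta_i$ can satisfy $|D_j(\theta_i)|>K^{-2}$. Take a maximal such family, and let $Y_j$ consist of the points $x_j\theta_i$.
\end{proof}

We now apply the construction of McGehee, Pigno and Smith \cite{MPS}. Let $h_j\in L^2(\T)$ be the function with non-negative spectrum, real mean and $\operatorname{Re}h_j=|D_j|$. Then $\|h_j\|_2\leq\sqrt2\|D_j\|_2$. Let $\zeta(s)=\max(0,\min(1,2-s))$, and define
\[
\pi_j=D_j\exp\Bigl(-\sum_{i>j}h_i\Bigr),\qquad\eta_j(y)=\max_{\alpha\in Y_j}\zeta\Bigl(\frac{\|y-\alpha\|}w\Bigr),\qquad\phi_j(\theta)=\pi_j(\theta)\eta_j(x_j\theta),
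\]
where $i$ runs over levels.

\begin{lemma}\label{lm:mps}
The spectrum of $\pi_j$ lies in $[t_j,\infty)$. Moreover $|\phi_j|\leq|\pi_j|\leq|D_j|$, $\sum_j|\phi_j|\leq2$, and $\operatorname{Re}\langle F,\phi_j\rangle\geq1-o(1)$ uniformly in $j$.
\end{lemma}

\begin{proof}
The exponential factor is the boundary value of an analytic function bounded by $1$ in the disc. This gives the first two claims. Since $s\leq2(1-e^{-s})$ for $s\in[0,1]$,
\[
\sum_j|\pi_j|\leq2\sum_j\bigl(1-e^{-|D_j|}\bigr)\prod_{i>j}e^{-|D_i|}\leq2.
\]
Next, $|1-e^{-z}|\leq|z|$ for $\operatorname{Re}z\geq0$, and $\|D_i\|_2^2\leq\|D_i\|_1$. Hence $\|\pi_j-D_j\|_2\leq\ell^{O(1)}X^{-(j+1)/2}$. By \eqref{eq:levels}, the spectrum of $\pi_j-D_j$ contains at most $X^j$ elements of $A$, so
\[
|\langle F,\pi_j-D_j\rangle|\leq KX^{j/2}\|\pi_j-D_j\|_2=o(1).
\]
Finally, $|\phi_j-\pi_j|\leq K^{-2}$ by Lemma \ref{lm:pieces}(ii), so $|\langle F,\phi_j-\pi_j\rangle|\leq1/K$.
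\end{proof}

\section{The reduced fractions}\label{sec:reduced}

Call $\alpha\in[0,1)$ \emph{major} if there are integers $b$ and $1\leq q\leq M^5$ with $|\alpha-b/q|\leq M^{-12}$, and in that case fix one such pair $(b,q)$. Otherwise call $\alpha$ \emph{minor}. Let $\cP_0$ be the set of primes in $(Q,Q']$ that divide none of the $x_j$ and none of the denominators $q$ attached to major elements of $\bigcup_jY_j$. Only $\ell^{O(1)}$ primes are excluded. Let $\cM_0$ be the set of products of at most $k$ distinct primes from $\cP_0$, including $1$. All its elements are at most $M$.

Fix $\alpha\in\bigcup_jY_j$. For $d\in\cM_0\setminus\{1\}$, the set $\{y\in\T:\|dy-\alpha\|\leq2w\}$ is the union of the \emph{$\alpha$-arcs with denominator $d$},
\[
\mathfrak a(d,i)=\Bigl\{y\in\T:\Bigl\|y-\frac{\alpha+i}d\Bigr\|\leq\frac{2w}d\Bigr\}\qquad(0\leq i<d).
\]
We give $\mathfrak a(d,i)$ a \emph{label} in $(\Q/\Z)^2$. It is $(1/d,i/d)$ if $\alpha$ is minor, and $((b+qi)/d,0)$ if $\alpha$ is major. The arc is \emph{reduced} if its label has order exactly $d$. When $\alpha=0$, this says that $i/d$ is a reduced fraction.

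\begin{lemma}\label{lm:labels}
Suppose that $y_1,\ldots,y_4$ lie in $\alpha$-arcs with labels $\lambda_1,\ldots,\lambda_4$, and that $\|y_1-y_2-y_3+y_4\|\leq w$. Then $\lambda_1-\lambda_2=\lambda_3-\lambda_4$. Moreover, distinct reduced $\alpha$-arcs have distinct labels and are more than $w$ apart.
\end{lemma}

\begin{proof}
Let $y_s\in\mathfrak a(d_s,i_s)$. Put $\sigma=\sum_s\pm1/d_s$ and $\tau=\sum_s\pm i_s/d_s$, with the signs of the hypothesis. These rationals have a common denominator at most $M^4$, and we have $|\sigma|\leq2$ and $\|\sigma\alpha+\tau\|\leq9w$.

Let $\alpha$ be minor. If $\sigma\neq0$, then $\alpha$ is within $9wM^4$ of a rational with denominator at most $2M^4$, which is impossible. So $\sigma=0$, and then $\|\tau\|<M^{-4}$ forces $\tau\in\Z$. If instead $\alpha$ is major, then multiplying by $q$ gives $\|\sigma b+q\tau\|\leq9M^{-15}+2M^{-7}<M^{-4}$, so $\sigma b+q\tau\in\Z$. This proves the first claim in both cases.

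The label of a reduced arc determines $d$. It then determines $i$, since $\gcd(q,d)=1$ in the major case. The separation follows on taking $y_3=y_4$.
\end{proof}

We next define a cutoff which detects that $p$ is absent from the denominator. For $p\in\cP_0$, put
\[
\omega_{p,\alpha}(y)=
\begin{cases}
\max_{u,v}\zeta(M^{15}\|vy-u\alpha\|)&\text{if $\alpha$ is minor},\\
\max_v\zeta(M^4\|qvy\|)&\text{if $\alpha$ is major},
\end{cases}
\]
where $1\leq u,v\leq M$ and $p\nmid v$. This function has Lipschitz constant at most $M^{16}$.

\begin{lemma}\label{lm:omega}
The following hold.
\begin{enumerate}
\item[(i)] Each coset of $p^{-1}\Z/\Z$ contains at most one point at which $\omega_{p,\alpha}\neq0$.
\item[(ii)] If $\|vy-\alpha\|\leq2w$, where $1\leq v\leq M$ and $p\nmid v$, then $\omega_{p,\alpha}(uy)=1$ for all $1\leq u\leq M$.
\item[(iii)] If $y$ lies in a non-reduced arc $\mathfrak a(d,i)$, then $\omega_{p,\alpha}((d/p)y)=1$ for some $p\mid d$.
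\end{enumerate}
\end{lemma}

\begin{proof}
For (i), suppose that $y$ and $y+i/p$ are two such points, with $p\nmid i$ and with witnesses $u,v$ and $u',v'$. If $\alpha$ is major, eliminating $y$ gives $\|qvv'i/p\|\leq4M^{-3}$. This is impossible, as $p\nmid qvv'i$ and $p\leq M$. If $\alpha$ is minor, eliminating $y$ gives
\[
\|vv'i/p-h\alpha\|\leq4M^{-14},\qquad h=vu'-v'u.
\]
Since $\|vv'i/p\|\geq1/M$, we have $h\neq0$. So $\alpha$ is within $4M^{-14}$ of a rational with denominator $p|h|\leq M^3$, a contradiction.

For (ii), we have $\|vuy-u\alpha\|\leq2Mw\leq M^{-15}$. If $\alpha$ is major, we also have $\|qvuy\|\leq2M^6w+M\|q\alpha\|\leq M^{-4}$.

In (iii), $\alpha$ must be major, and some $p\mid d$ divides $b+qi$. Then $q(d/p)y$ is within $2qw+|q\alpha-b|\leq M^{-4}$ of the integer $(b+qi)/p$.
\end{proof}

We can now define the test function for the $m$-th dilate. For a level $j$, a prime $p\in\cP_0$ and $m\in\cM_0$, let
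\begin{gather*}
\Omega_{j,p}(\theta)=\max_{i\geq j}\max_{\alpha\in Y_i}\omega_{p,\alpha}(x_i\theta),\qquad
\kappa_{j,m}(\theta)=\prod_{p\mid m}\bigl(1-\Omega_{j,p}((m/p)\theta)\bigr),\\
\psi_{j,m}(\theta)=\phi_j(m\theta)\kappa_{j,m}(\theta).
\end{gather*}
The product $\kappa_{j,m}$ plays the part of the M\"obius inversion in \cite{Beker}. Put $R=\sum_j|Y_j|\leq\ell^{O(1)}$. Since $p\nmid x_i$, Lemma \ref{lm:omega}(i) shows that
\begin{equation}\label{eq:coset}
\text{$\Omega_{j,p}$ is non-zero at no more than $R$ points of any coset of $p^{-1}\Z/\Z$.}
\end{equation}

\begin{lemma}\label{lm:psi}
Let $j$ be a level and $m=gd\in\cM_0$.
\begin{enumerate}
\item[(i)] If $\psi_{j,m}(\theta)\neq0$ and $p\in\cP_0$ does not divide $m$, then $\Omega_{i,p}(u\theta)=1$ for all levels $i\leq j$ and all $1\leq u\leq M$.
\item[(ii)] The sum of $|\psi_{i,m'}|$ over all levels $i$ and all $m'\in\cM_0$ is at most $2(k+1)$.
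\item[(iii)] If $\psi_{j,m}(\theta)\neq0$ and $d>1$, then $x_jg\theta$ lies in a reduced $\alpha$-arc with denominator $d$, for some $\alpha\in Y_j$.
\item[(iv)] $\operatorname{Re}\langle T_mF,\psi_{j,m}\rangle\geq1-o(1)$, uniformly in $j$ and $m$.
\item[(v)] For every $a\in\Z$, we have $|\langle e(ag\,\cdot),\psi_{j,m}\rangle|\leq\|D_j\|_1\prod_{p\mid d}(1_{p\mid a}+R/p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\psi_{j,m}(\theta)\neq0$, then $\|mx_j\theta-\alpha\|\leq2w$ for some $\alpha\in Y_j$. So (i) follows from Lemma \ref{lm:omega}(ii). Also $x_jg\theta$ lies in an $\alpha$-arc with denominator $d$ when $d>1$. If this arc were not reduced, Lemma \ref{lm:omega}(iii) would give $\kappa_{j,m}(\theta)=0$. This proves (iii).

Suppose that $\psi_{i,m'}(\theta)$ and $\psi_{j,m}(\theta)$ are both non-zero, with $i\leq j$. If some $p$ divided $m'$ but not $m$, then (i) with $u=m'/p$ would give $\kappa_{i,m'}(\theta)=0$. Hence $m'\mid m$. The values of $m$ that contribute at $\theta$ thus form a chain under divisibility, so there are at most $k+1$ of them. Each contributes at most $2$ by Lemma \ref{lm:mps}, and (ii) follows.

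For the last two parts, we average over the translates $\theta+\sum_{p\mid m}i_p/p$, where the $i_p$ are independent and uniform modulo $p$. The functions $T_mF$ and $T_m\phi_j$ are unaffected. The factor of $\kappa_{j,m}$ indexed by $p$ depends only on $i_p$, and by \eqref{eq:coset} it equals $1$ for all but $R$ values of $i_p$. So the average of $\kappa_{j,m}$ is $1-O(kR/Q)$, whence
\[
\langle T_mF,\psi_{j,m}\rangle=\langle F,\phi_j\rangle+O(KkR/Q).
\]
This gives (iv). Similarly, the average of $e(ag\theta)\kappa_{j,m}(\theta)$ has the same modulus as a product of averages over the individual $i_p$, each of modulus at most $1$. If $p\mid d$ and $p\nmid a$, then $e(agi_p/p)$ has mean zero, and the corresponding average has modulus at most $R/p$. This gives (v).
\end{proof}

\section{An approximate identity}\label{sec:identity}

For a set of small doubling, \eqref{eq:nuB} provides a function of small norm and small support which equals $1$ on the set. Here we obtain an approximate substitute for $A\cap I$, which need not have small doubling.

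\begin{proposition}\label{prop:identity}
Let $I$ be an interval with $|A\cap I|\leq W$. There is a function $\nu\colon\Z\to\R$, supported on at most $\exp(\ell^{6\delta})W$ points, such that
\[
\wn\nu\leq\exp(\ell^{6\delta})\qquad\text{and}\qquad\sum_{a\in A\cap I}|1-\nu(a)^r|\leq\frac{3W}X.
\]
\end{proposition}

Throughout the section, let $B=A\cap I$ and $X_1=\exp(\ell^{3\delta})$. We first cover most of $B$ by very few structured sets. The bound on their number rests on Bedert's observation \cite[\S5]{Bedert} that $B$ cannot contain many large subsets whose joint additive energies are all small.

\begin{lemma}\label{lm:cover}
There are at most $2K$ finite sets $C_i\subseteq\Z$, with $|C_i|\geq W/X_1$ and $|C_i-C_i|\leq X_1^3W$, which cover all but at most $W/X$ elements of $B$.
\end{lemma}

\begin{proof}
Suppose that $C_1,\ldots,C_{i-1}$ leave more than $W/X$ elements of $B$ uncovered. By Lemma \ref{lm:energy}, the uncovered part contains a set $B_i$ with $|B_i|\geq X^{-O(1)}W$ and $|B_i+B_i|\leq X^{O(1)}|B_i|$. Call a translate of $B_i$ \emph{popular} if it contains at least $W/X_1$ elements of $B$. Let $C_i$ be the union of the popular translates, so that $C_i\supseteq B_i$. A maximal disjoint family of popular translates has at most $X_1$ members. Hence $C_i$ is covered by at most $X_1$ translates of $B_i^+$, and $|C_i-C_i|\leq X_1^2|3B_i-3B_i|\leq X_1^3W$.

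It remains to bound the number of steps. If $i<i'$, then $B_{i'}$ misses $C_i$, so $|(z+B_i)\cap B_{i'}|<W/X_1$ for every $z$. By Parseval,
\[
\|S_{B_{i'}}\overline{S_{B_i}}\|_2^2\leq\frac{\sum_z|(z+B_i)\cap B_{i'}|^2}{|B_i|^2|B_{i'}|^2}\leq\frac{W}{X_1|B_i||B_{i'}|}\leq\frac{X^{O(1)}}{X_1W}.
\]
With $u=c1_I$, two applications of Cauchy--Schwarz give
\[
\int|\widehat u|\,|S_{B_i}S_{B_{i'}}|^{1/2}\leq\bigl(\|\widehat u\|_1\|\widehat u\|_2\|S_{B_i}S_{B_{i'}}\|_2\bigr)^{1/2}\leq X_1^{-1/5}.
\]
Comparing each term with the largest shows that $\sum_i|S_{B_i}|\leq1+\sum_{i<i'}|S_{B_i}S_{B_{i'}}|^{1/2}$. If the process ran for $s=\lfloor2K\rfloor$ steps, we would therefore have
\[
s\leq\sum_{i\leq s}\langle\widehat u,S_{B_i}\rangle\leq K+s^2X_1^{-1/5},
\]
which is false.
\end{proof}

The sets $C_i$ may overlap very unevenly. We even out the overlap by a ball-growing argument.

\begin{proof}[Proof of Proposition \ref{prop:identity}]
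Let $S=\lceil30/\delta\rceil$ and $C_{i,0}=C_i$. For $s\geq0$, write $i\sim_si'$ if $|C_{i,s}^+\cap C_{i',s}^+|\geq W/X_1$. This relation is reflexive and symmetric. Define
\[
C_{i,s+1}=\bigcup_{i'\sim_si}C_{i',s},\qquad\deg_s(i)=|\{i':i'\sim_si\}|\in[1,2K].
\]

We claim that $|C_{i,s}-C_{i,s}|\leq X_1^{O(1)}W$ for $s\leq2S$. Assume this for some $s$, and write $U_i=C_{i,s}^+$. The Pl\"unnecke--Ruzsa inequality gives $|U_i-U_i|\leq X_1^{O(1)}W$. If $i'\sim_si$, the triangle inequality through $U_i\cap U_{i'}$ gives $|U_i-U_{i'}|\leq X_1^{O(1)}W$. If also $i''\sim_si$, the triangle inequality through $U_i$ gives $|U_{i'}-U_{i''}|\leq X_1^{O(1)}W$. Summing over $i'$ and $i''$ proves the claim for $s+1$.

Now put
\[
N=\frac1S\sum_{\substack{1\leq s<2S\\s\text{ odd}}}\ \sum_i\frac{\nu_{C_{i,s}}}{\deg_s(i)}.
\]
Then $0\leq N\leq2K$. By the claim and \eqref{eq:nuB}, we have $\wn N\leq X_1^{O(1)}$, and $N$ is supported on at most $X_1^{O(1)}W$ points.

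Call $a$ \emph{bad} if $a\in C_{i,s}^+\cap C_{i',s}^+$ for some $s<2S$ and some $i\not\sim_si'$. There are $O(K^2W/X_1)$ bad points. If $a$ is not bad, then for each $s$ the indices $i$ with $a\in C_{i,s}^+$ are pairwise related, so each has degree at least the number of these indices. Hence $N(a)\leq1$.

For a lower bound, let $a\in C_i$. By the pigeonhole principle, some odd $s<2S$ satisfies $\deg_{s+1}(i)\leq(2K)^{1/S}\deg_{s-1}(i)$. Suppose that $i'\sim_{s-1}i$. Then $C_{i',s}\supseteq C_i$, so $\nu_{C_{i',s}}(a)=1$. Moreover, every $i''\sim_si'$ has $C_{i'',s+1}\supseteq C_i$, and hence $i''\sim_{s+1}i$. Thus $\deg_s(i')\leq\deg_{s+1}(i)$. It follows that
\[
N(a)\geq\frac{\deg_{s-1}(i)}{S\deg_{s+1}(i)}\geq\frac{(2K)^{-1/S}}S\geq\ell^{-\delta/2}.
\]

Finally, let $\tau=\lceil\ell^{2\delta}\rceil$ and $\nu=1-(1-N)^\tau$. This is a polynomial in $N$ without constant term. Its support lies in that of $N$, and $\wn\nu\leq(1+\wn N)^\tau\leq\exp(O(\ell^{5\delta}))$. At every point we have $|1-\nu^r|\leq K^{O(\tau r)}=X_1^{o(1)}$, so the bad points contribute at most $W/X$ to the sum in the statement. At all other points $0\leq\nu\leq1$. Among these, the uncovered elements of $B$ contribute at most $W/X$, and each covered element contributes at most $r\exp(-\tau\ell^{-\delta/2})\leq1/X$.
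\end{proof}

\section{Convolutions and reduced arcs}\label{sec:sums}

For each level $j$, let $u_j=c1_{[t_j,\infty)}$. Let $\nu_j$ be given by Proposition \ref{prop:identity} with $I=[t_j,\infty)$ and $W=X^j$; it is non-zero by \eqref{eq:levels}. Put $F_j^*=\widehat{u_j\nu_j^r}$. We show that $F_j^*$ has little mass on reduced arcs once a few primes have been removed.

\begin{proposition}\label{prop:sums}
There is a set $\cB$ of at most $Q^{1/2}$ primes with the following property. Let $\cM$ be the set of elements of $\cM_0$ with no prime factor in $\cB$. For a level $j$ and $\alpha\in Y_j$, let $\mathfrak R_d$ be the union of the reduced $\alpha$-arcs with denominator $d$, and put
\[
f_{j,\alpha}(\theta)=\sum_{d\in\cM\setminus\{1\}}|D_j(d\theta)|\,1_{\mathfrak R_d}(x_j\theta).
\]
Then $\int|F_j^*|f_{j,\alpha}\leq1/X$.
\end{proposition}

\begin{proof}
Fix $j$ and $\alpha$, and write $x=x_j$, $\nu=\nu_j$ and $\xi=Q^{-1/4}$. Let $U_1,\ldots,U_r,U_1',\ldots,U_r'$ be independent random points of $\T$ with density $|\widehat\nu|/\wn\nu$. Since $\|\nu\|_\infty\leq\wn\nu$, this density is at most $\exp(\ell^{6\delta})X^j$. The differences $\Delta_i=x(U_i-U_i')$ are independent and identically distributed.

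\emph{Choice of $\cB$.} Suppose that $z=y-y'$, where $y$ and $y'$ lie in reduced $\alpha$-arcs with denominators in $\cM_0$. By Lemma \ref{lm:labels}, the difference of the two labels depends only on $z$. Call it $\lambda(z)$, and let $P(z)$ be the set of primes dividing its order. For all other $z$, put $P(z)=\emptyset$. Since $|P(z)|\leq2k$, at most $2k/\xi$ primes satisfy $\mathbb P(p\in P(\Delta_1))\geq\xi$. Let $\cB$ consist of these primes, for all $j$ and $\alpha$. Then $|\cB|\leq2kR/\xi\leq Q^{1/2}$.

Write $f=f_{j,\alpha}$. Reduced arcs are disjoint, so $0\leq f\leq1$. As $F_j^*$ is the convolution of $\widehat{u_j}$ with $r$ copies of $\widehat\nu$,
\begin{equation}\label{eq:conv}
\int|F_j^*|f\leq K\exp(r\ell^{6\delta})\sup_{\theta_0\in\T}\mathbb Ef(\theta_0+U_1+\cdots+U_r).
\end{equation}
Fix $\theta_0$. Partition $\T$ into intervals of length $w$. Call an interval \emph{heavy} if it contains $xU_1$ with probability at least $\xi$, and \emph{light} otherwise.

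\emph{Heavy intervals.} There are at most $1/\xi$ of these. By Lemma \ref{lm:labels}, a translate of one of them meets at most one reduced arc. If $\mathfrak a$ is an arc with denominator $d$, then $\gcd(x,d)=1$, so each coset of $d^{-1}\Z/\Z$ contains at most one $\theta$ with $x\theta\in\mathfrak a$. Hence
\[
\int|D_j(d\theta)|1_{\mathfrak a}(x\theta)\,d\theta\leq\frac{\|D_j\|_1}d\leq\frac{\ell^{O(1)}}{X^jQ}.
\]
Now condition on all the variables except $U_i$, and use the bound on the density. The event that $xU_i$ lies in a heavy interval contributes at most $\xi^{-1}\exp(\ell^{6\delta})\ell^{O(1)}/Q\leq\xi$ to the expectation in \eqref{eq:conv}. Therefore
\begin{equation}\label{eq:heavy}
\mathbb Ef(\theta_0+U_1+\cdots+U_r)\leq r\xi+\beta,\qquad\beta=\mathbb P\bigl((U_1,\ldots,U_r)\in\cE\bigr).
\end{equation}
Here $\cE$ is the set of $(\theta_1,\ldots,\theta_r)$ such that every $x\theta_i$ with $i\geq1$ lies in a light interval, and $x(\theta_0+\theta_1+\cdots+\theta_r)\in\mathfrak R_d$ for some $d\in\cM\setminus\{1\}$.

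\emph{Light intervals.} Let $\mathcal H$ be the event that all the tuples
\[
(U_1,\ldots,U_i,U_{i+1}',\ldots,U_r')\qquad(0\leq i\leq r)
\]
lie in $\cE$. We bound its probability from below by a path-counting argument in the manner of Katz and Tao \cite{KT}. Let $\cE_0=\cE$. Let $\cE_i$ consist of the tuples in $\cE_{i-1}$ that stay in $\cE_{i-1}$ with probability at least $\beta/(2r)$ when their $i$-th coordinate is resampled. By Fubini's theorem, $\cE_{i-1}\setminus\cE_i$ has probability at most $\beta/(2r)$, so $\cE_r$ has probability at least $\beta/2$. Starting in $\cE_r$ and resampling the coordinates $r,r-1,\ldots,1$ in turn, we find that
\[
\mathbb P(\mathcal H)\geq(\beta/(2r))^{r+1}.
\]

Suppose that $\mathcal H$ occurs, and let $y_i$ be the point of a reduced arc determined by the $i$-th tuple. Then $y_i-y_{i-1}=\Delta_i$. So $P(\Delta_i)$ is disjoint from $\cB$, and the labels telescope:
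\[
\lambda(\Delta_1)+\cdots+\lambda(\Delta_r)=\lambda(y_r-y_0).
\]
The order of the right-hand side has at most $2k<r$ prime factors. The sets $P(\Delta_i)$ therefore cannot all be non-empty and pairwise disjoint.

If $P(\Delta_i)=\emptyset$, then $y_i$ and $y_{i-1}$ lie in the same arc by Lemma \ref{lm:labels}. Then $xU_i'$ is within $w$ of $xU_i$ and lies in a light interval, which has probability at most $3\xi$. For $i\neq i'$, independence shows that $P(\Delta_i)$ and $P(\Delta_{i'})$ share a prime outside $\cB$ with probability at most $2k\xi$. Thus
\[
\mathbb P(\mathcal H)\leq3r\xi+r^2k\xi\leq4r^3\xi.
\]
Comparing the two bounds gives $\beta\leq2r(4r^3\xi)^{1/(r+1)}$. Hence $r\xi+\beta\leq\exp(-\ell^{7\delta}/(10r))$. Since $r\ll\log\ell$, the proposition follows from \eqref{eq:conv} and \eqref{eq:heavy}.
\end{proof}

\section{Putting everything together}\label{sec:together}

We use Jackson's theorem in the following form: a function on $\T$ with Lipschitz constant $L$ is uniformly within $O(L/V)$ of a trigonometric polynomial of degree less than $V$.

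\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $\cP=\cP_0\setminus\cB$, and let $\cM$ be as in Proposition \ref{prop:sums}. The primes removed from $(Q,Q']$ have reciprocal sum $o(1)$. By Mertens' theorems, $Z\asymp\ell^{1-8\delta}$ and $\sum_{p\in\cP}1/p\leq\log\ell$.

Let $g$ run over all products of distinct primes from $\cP$, so that $Z=\sum_g1/g$ and $H=\sum_gT_gF/g$. If $g$ is chosen with probability $1/(gZ)$, its expected number of prime factors is at most $\log\ell\leq k/2$. Markov's inequality gives $\sum_{m\in\cM}1/m\geq Z/2$.

Our test function is $\Phi=\sum_j\sum_{m\in\cM}\psi_{j,m}$. By Lemma \ref{lm:psi}(ii),
\begin{equation}\label{eq:pair}
2(k+1)\|H\|_1\geq\operatorname{Re}\langle H,\Phi\rangle=\operatorname{Re}\sum_j\sum_{m\in\cM}\sum_g\frac{\langle T_gF,\psi_{j,m}\rangle}g.
\end{equation}
We split the terms into three classes.

\emph{The terms with $g=m$.} By Lemma \ref{lm:psi}(iv), these contribute at least $(1-o(1))JZ/2$.

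\emph{The terms with $g\nmid m$.} Here some prime $p$ divides $g$ but not $m$. Let $j_0$ be the smallest level. Parts (i) and (ii) of Lemma \ref{lm:psi} give
\[
\sum_j\sum_{m:\,p\nmid m}|\psi_{j,m}|\leq2(k+1)\Omega_{j_0,p}.
\]
For $p\mid g$ the function $T_gF$ has period $1/p$, so $\int|T_gF|\,\Omega_{j_0,p}\leq KR/p$ by \eqref{eq:coset}. The total contribution therefore has modulus at most
\[
2(k+1)KR\sum_g\frac1g\sum_{p\mid g}\frac1p\leq\ell^{O(1)}\sum_{p>Q}\frac1{p^2}=o(1).
\]

\emph{The terms with $m=gd$ and $d>1$.} We show that these contribute $o(1)$ for each level $j$, uniformly. Write
\[
F=F_j^-+F_j'+F_j^*,\qquad F_j^-=F-\widehat{u_j},\qquad F_j'=\widehat{u_j}-F_j^*.
\]

The spectrum of $F_j^-$ lies below $t_j$. By Lemma \ref{lm:mps} and the inequality $m\geq2g$, the function $T_gF_j^-\cdot\overline{T_m\pi_j}$ has spectrum in $(-\infty,-t_j]$. Its $L^1$ norm is at most $K$. The remaining factor of $\psi_{j,m}$ is $\eta_j(mx_j\theta)\kappa_{j,m}(\theta)$, and its Lipschitz constant is at most
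\[
(M^{21}+kM^{17})\max_{i\geq j}x_i\leq M^{-18}t_j,
\]
because $x_i\leq M^{-40}t_i\leq M^{-40}t_j$ for $i\geq j$. By Jackson's theorem with $V=t_j$, we get $\langle T_gF_j^-,\psi_{j,m}\rangle\ll KM^{-18}$. There are at most $M^2$ pairs $(g,m)$, so $F_j^-$ contributes $o(1)$.

By Proposition \ref{prop:identity}, the moduli of the coefficients of $F_j'$ sum to at most $3KX^{j-1}$. Each of its frequencies $a$ has $O(\ell^9)$ prime factors by \eqref{eq:standing}, so
\[
\sum_{d\in\cM}\prod_{p\mid d}\Bigl(1_{p\mid a}+\frac Rp\Bigr)\leq\Bigl(1+\sum_{p\in\cP}\Bigl(1_{p\mid a}+\frac Rp\Bigr)\Bigr)^k\leq\ell^{O(k)}.
\]
By Lemma \ref{lm:psi}(v), the contribution of $F_j'$ has modulus at most
\[
Z\cdot3KX^{j-1}\cdot\|D_j\|_1\,\ell^{O(k)}\leq\ell^{O(k)}/X=o(1).
\]

Finally, Lemma \ref{lm:psi}(iii) shows that for each $g$,
\[
\sum_{d>1:\,gd\in\cM}|\psi_{j,gd}(\theta)|\leq\sum_{\alpha\in Y_j}f_{j,\alpha}(g\theta).
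\]
By Proposition \ref{prop:sums}, the contribution of $F_j^*$ has modulus at most $ZR/X=o(1)$.

Altogether, the right-hand side of \eqref{eq:pair} is at least $(1-o(1))JZ/2$. Since $J\asymp\ell^{1-\delta}$ and $k\ll\log\ell$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We may assume \eqref{eq:standing}. Lemma \ref{lm:sieve} and Proposition \ref{prop:main} give
\[
\|G\|_1\gg\frac Z\ell\cdot\frac{\ell^{1-\delta}Z}{\log\ell}\gg\frac{\ell^{2-17\delta}}{\log\ell}.
\]
As $\delta$ can be taken arbitrarily small, the theorem follows, and with it Theorems \ref{thm:L1} and \ref{thm:new}.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The sum of the moduli of the coefficients of $\prod_i(1-z^{a_i})$ is at least $f(n)$. Theorem \ref{thm:new} thus shows that expanding such products cannot yield solutions of polynomial size to the Prouhet--Tarry--Escott problem, which is one of the motivations for studying $f$ (see \cite{Borwein}). Likewise, by Koksma's inequality, Theorem \ref{thm:L1} shows that the discrepancy of $a_1\theta,\ldots,a_n\theta$ modulo $1$ has mean at least $(\log n)^{2-o(1)}/n$ for any positive integers $a_i$.

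We have not determined the order of $\log f(n)$, whose exponent now lies between $2$ and $4$. Since Theorem \ref{thm:L1} is sharp, no argument that passes only through the $L^1$ norm of the logarithm can raise the exponent $2$. Further progress must use that the logarithm is bounded above at every point.

\begin{question}
Is $\log f(n)=(\log n)^{4+o(1)}$?
\end{question}

\section{AI statement}

The arguments and the text of this paper were produced by an AI system. Ideas taken from earlier work are credited where they are used.

\appendix

\section{Reduction to small frequencies}\label{app:model}

We follow Bedert \cite[\S\S5--6]{Bedert}, but preserve longer relations so as to control the $L^1$ norm. A set is \emph{dissociated} if its subset sums are distinct. Rudin's inequality (see \cite{TV}) states that $\|\widehat u\|_q\ll\sqrt q\,\|\widehat u\|_2$ whenever $q\geq2$ and the support of $u$ is dissociated.

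\begin{proof}[Proof of Proposition \ref{prop:model}]
Lemma \ref{lm:sieve} gives $\|F\|_1\ll\ell^3$. Let $\Gamma=\{\gamma_1,\ldots,\gamma_d\}$ be a maximal dissociated subset of $A$. By the inequalities of H\"older and Rudin, and since $\|F\|_\infty\leq n$,
\[
1\leq\langle F,S_\Gamma\rangle\leq\|F\|_{\ell/(\ell-1)}\|S_\Gamma\|_\ell\ll\ell^3\sqrt{\ell/d}.
\]
Hence $d\ll\ell^7$. By maximality, each $a\in A$ can be written as $\sum_i\varepsilon_i(a)\gamma_i$ with $\varepsilon_i(a)\in\{0,\pm1\}$.

Put $L=n^4d$. Consider the vectors $\mu\in\Z^d$ that satisfy exactly the same integer relations $\sum_is_i\mu_i=0$ with $\sum_i|s_i|\leq L$ as $(\gamma_1,\ldots,\gamma_d)$ does. Choose one for which $W=\max_i|\mu_i|$ is least, and take a prime $p\in(LW,2LW]$. Suppose that $W\geq(3L)^d$. By the pigeonhole principle there are an integer $v\not\equiv0\pmod p$ and a vector $\mu'\equiv v\mu\pmod p$ with $\max_i|\mu_i'|\leq p/(3L)<W$. For each of $\mu$ and $\mu'$, a relation with $\sum_i|s_i|\leq L$ holds if and only if it holds modulo $p$. So $\mu'$ contradicts the minimality of $W$, and we conclude that $W<(3L)^d$.

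Define $\iota(a)=\sum_i\varepsilon_i(a)\mu_i$. Then $|\iota(a)|\leq\exp(O(\ell^8))$, and
\begin{equation}\label{eq:relations}
\sum_{a\in A}s_aa=0\iff\sum_{a\in A}s_a\iota(a)=0\qquad\text{whenever }\sum_{a\in A}|s_a|\leq n^4.
\end{equation}
In particular, $\iota$ is injective and never zero. Let $c'(\iota(a))=c(a)$, and let $c'$ vanish elsewhere.

Truncate the series $G_c$ and $G_{c'}$ at $m=n^2$. By \eqref{eq:tail}, this changes their $L^1$ norms by at most $1$. The truncations are bounded by $n^2$, and by \eqref{eq:relations} their moduli have equal moments of every even order up to $n^2$. By Jackson's theorem, $|t|$ is within $O(1)$ on $[-n^2,n^2]$ of an even polynomial of degree at most $n^2$. The two $L^1$ norms therefore differ by $O(1)$.
\end{proof}

\end{document}
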